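\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\wt}{\widetilde}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\iso}{\stackrel{\sim}{\longrightarrow}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{Th}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\theoremstyle{definition}
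\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Geometric Langlands over $\bZ/p^n\bZ$]{The geometric Langlands correspondence for $GL_r$ over $\bZ/p^n\bZ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a curve over a complete discrete valuation ring of mixed characteristic we prove the de Rham geometric Langlands correspondence for $GL_r$ modulo every power of $p$, over an open subset of the Hitchin base. For every prime $p$ this subset may be taken to be the locus of smooth spectral curves, and for large $p$ the locus of integral ones. Modulo the maximal ideal we recover equivalences of Bezrukavnikov--Braverman and Groechenig. We deduce that Hecke eigensheaves exist over the $p$-adic integers, and that functions on the space of connections over $W_{n+1}(k)$ are Witt vectors of functions on the Hitchin base.
\end{abstract}

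\maketitle

\section{Introduction}

\subsection{}\label{setup}
Let $R$ be a complete discrete valuation ring of characteristic $0$, with uniformizer $\pi$ and algebraically closed residue field $k$ of characteristic $p$. Put $R_n=R/\pi^{n+1}$. Let $C$ be a smooth projective curve over $R$ with connected fibers of genus $g\ge2$, and let $r\ge2$.

The $p$-curvature assigns to a rank $r$ connection on the special fiber of $C$ a point of the Hitchin base $B$ of the Frobenius twist of this fiber. Fix a nonempty open subset $B^\circ\subset B$ such that one of the following holds:
\begin{itemize}
\item[(S)] the spectral curves over $B^\circ$ are smooth ($p$ is arbitrary);
\item[(I)] the spectral curves over $B^\circ$ are integral, and $p>2r^2(g-1)+1$.
\end{itemize}
Let $\Loc_n$ be the stack over $R_n$ of connections of rank $r$ and degree $0$ whose reduction lies over $B^\circ$. Let $\Bun^d$ be the stack of bundles of rank $r$ and degree $d-r(r-1)(g-1)$, with the scalar automorphisms removed. Crystalline $D$-modules on $\Bun^d$ over $R_n$ can be localized to $B^\circ$ (\S\ref{local}), and we denote the resulting category by $\cC^d_n$. In Theorem \ref{main} we construct equivalences
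\begin{equation}\label{equiv}
\Phi^d_n: D^b(\QCoh(\Loc_n)_d)\iso D^b(\cC^d_n),\qquad n\ge0,\ d\in\bZ,
\end{equation}
where the subscript $d$ is the weight of the scalar automorphisms. They take tensor product with the universal connection to the Hecke operator. They are compatible with reduction, and so give a $p$-adic equivalence over $R$ in the limit. For $n=0$ such an equivalence is due to Bezrukavnikov and Braverman \cite{bb} in case (S), and to Groechenig \cite{g} in case (I).

\subsection{}
The proofs in characteristic $p$ rest on the fact that differential operators form an Azumaya algebra on the cotangent bundle. This fails modulo $p^2$. Stewart and Vologodsky \cite{sv} showed that over $W_{n+1}(k)$ the center is the ring of Witt vectors of the center modulo $p$; thus most central elements do not lift. We therefore deform the kernel of the equivalence directly.

The deformation of $\cC^d_0$ to $\cC^d_n$ could a priori correspond to a noncommutative deformation of $\Loc_0$. Locally the obstruction to lifting the kernel is a bivector field. The Hecke operator acts on bivector fields as the coproduct of the exterior algebra, and the obstruction has to be primitive. So it vanishes. Next, the commutativity of Hecke operators singles out one local lifting for each lifting of the eigenvalue. Finally, a $\delta$-module supported on the Hitchin section removes the automorphisms of the local liftings, and they glue.

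\subsection{}
There are two applications. Theorem \ref{aut} attaches a $p$-adic Hecke eigensheaf to every connection on $C$ whose reduction has a smooth spectral curve. Theorem \ref{witt} says that for $R=W(k)$
$$\Gamma(\Loc_n,\cO)\simeq W_{n+1}(\cO(B^\circ)).$$
This lifts the $p$-curvature Hitchin map to all $n$. It is the image under (\ref{equiv}) of the theorem of \cite{sv}.

\subsection{}
Over a field of characteristic $0$ the correspondence is a theorem of Gaitsgory, Raskin and their collaborators \cite{gr}; the eigensheaves for $GL_r$ go back to Drinfeld, Laumon and \cite{fgv}. Spreading these out would leave aside an unspecified set of primes, and we do not use them. Chen and Zhu \cite{cz} extended \cite{bb} to other groups. Bezrukavnikov and Travkin \cite{bt} applied \cite{bb} to opers in characteristic $0$. The case $r=1$ is Laumon's Fourier transform \cite{l}. We know of no earlier form of (\ref{equiv}) with $r>1$ and $n>0$.

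Deformations of Fourier--Mukai kernels are studied in \cite{to} and \cite{abp}, and the Hochschild cohomology of differential operators modulo $p^n$ in \cite{ti}. Section \ref{charp} reproves the case $n=0$ in the form we need, by Deligne's argument from geometric class field theory. The use of the Hitchin section imitates the Whittaker normalization.

We treat only the Hecke operator of the standard representation. In case (I) its compatibility with (\ref{equiv}) is proved outside a subset of codimension at least $3$ in the support of the kernel (\S\ref{hecke}). In case (S) nothing is removed.

\section{Differential operators modulo $\pi^{n+1}$}

\subsection{}\label{gerbes}
A subscript $n$ denotes reduction to $R_n$, and $Y'$ is the Frobenius twist of $Y_0$. A $D$-module is a quasi-coherent sheaf with an integrable connection relative to $R_n$. A \emph{splitting} of a $\mathbb G_m$-gerbe is an invertible twisted sheaf.

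We recall the facts needed from \cite{bmr} and \cite[\S3]{bb}. For a smooth $k$-scheme $S$ the sheaf $D_S$ is an Azumaya algebra on $T^*S'$. So $D$-modules are twisted sheaves for a gerbe $\cG_S$. A morphism $Z\to S$ of smooth schemes gives a diagram
$$T^*Z'\stackrel{\iota}{\longleftarrow}Z'\times_{S'}T^*S'\stackrel{\pr}{\longrightarrow}T^*S'.$$
Each of the two transfer bimodules identifies $\iota^*\cG_Z$ with $\pr^*\cG_S$. Under these identifications the inverse image is $\iota_*L\pr^*$ and the direct image is $R\pr_*L\iota^*$. The two identifications differ by a line bundle, which we shall not need to know.

Let $\cY$ be a smooth algebraic stack over $k$. The gerbes of its smooth charts $S\to\cY$ glue to a gerbe on the classical cotangent stack $T^*\cY'$, and $D$-modules on $\cY$ are the twisted sheaves for this gerbe. Indeed, if $N$ is a $D$-module on $\cY$, the two pullbacks of $N_S$ to $S\times_\cY S$ agree. Hence the $p$-curvature of $N_S$ vanishes along the fibers of $S\to\cY$. So $N_S$ lives on the closed subscheme $S'\times_{\cY'}T^*\cY'$ of $T^*S'$, and there the two kinds of descent data coincide.

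\subsection{}\label{local}
Now let $\cY$ be smooth over $R$ and let $V\subset T^*\cY'$ be open. A $D$-module $N$ on $\cY_n$ \emph{vanishes on $V$} if all the twisted sheaves $\pi^iN/\pi^{i+1}N$ do. Such modules form a localizing subcategory, and we write $\Mod_n(V)$ for the quotient. It is an $R_n$-linear Grothendieck category. Its objects killed by $\pi$ form the category $\Mod_0(V)$ of twisted quasi-coherent sheaves on $V$.

For an $R_n$-algebra $A$ let $\Mod_A(V)$ be the category of objects of $\Mod_n(V)$ with an action of $A$. Such an object $P$ is \emph{flat} if $P\otimes_A-$ is exact.

\begin{lm}\label{support}
Let $V_1\subset V$ be open and let $Z\subset V_1$ be closed in $V$. Restriction identifies the objects supported on $Z$ in $\Mod_n(V)$ and in $\Mod_n(V_1)$.
\end{lm}
\begin{proof}
Restriction $j^*$ has a right adjoint $j_*$, which on objects killed by $\pi$ is the direct image of twisted sheaves. Being left exact, $j_*$ preserves the property of being supported on $Z$. If $N$ is supported on $Z$, so are the kernel and cokernel of $N\to j_*j^*N$. They vanish on $V_1$, hence are zero.
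\end{proof}

From now on, unless $V=T^*\cY'$, we assume that $V$ is a scheme lying over an open substack $[Y/G]\subset\cY$, where $G=PGL_N$ acts linearly on a smooth quasi-projective $R$-scheme $Y$. This will hold in all our examples. The next lemma and \S\ref{obstr} are used only for such $V$, and for $V=T^*C'$, which is of this form with $N=1$.

\begin{lm}\label{flat}
Every object of $\Mod_n(V)$ is a quotient of a direct sum of $R_n$-flat objects whose reductions are locally free twisted sheaves of finite rank.
\end{lm}
\begin{proof}
For an equivariant vector bundle $\cF$ on $Y$ consider the Chevalley--Eilenberg complex $K_\bullet=D_Y\otimes_\cO\cF\otimes\bigwedge^\bullet\mathfrak g$. Then $\Ind\cF=H_0(K_\bullet)$ is a $D$-module on $[Y/G]$, and a map from it to $N$ is an equivariant $\cO$-linear map $\cF\to N$. By the resolution property \cite{th} these modules generate.

Modulo $\pi$, $K_\bullet$ is a complex of vector bundles on $T^*Y'$ of length $\dim G$. The elements $\xi^p-\xi^{[p]}$, $\xi\in\mathfrak g$, kill its homology and act on its terms through the moment map $\mu$. So it is exact off $\mu^{-1}(0)$. Over $V$ the stabilizers are trivial, so there $\mu^{-1}(0)$ is smooth of codimension $\dim G$. By the acyclicity lemma \cite{ps}, near the preimage of $V$ the complex resolves a maximal Cohen--Macaulay, hence locally free, sheaf on $\mu^{-1}(0)$. Since the terms of $K_\bullet$ are flat over $R_n$, it follows that $\Ind\cF$ is flat in $\Mod_n(V)$.
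\end{proof}

Thus $\Mod_A(V)$ has enough flat objects. If $A$ is flat over $R_n$, then for $P$ bounded above and $N$ killed by $\pi$ we get
\begin{equation}\label{adj}
\RHom_A(P,N)=\RHom_{A_0}(P\otimes^L_AA_0,N).
\end{equation}

\subsection{}\label{obstr}
Let $\wt A$ be a flat $R_{n+1}$-algebra, $I=\pi^{n+1}\wt A$ and $A=\wt A/I$. A \emph{lifting} of a flat object $P\in\Mod_A(V)$ is a flat object over $\wt A$ whose reduction is identified with $P$. The following is standard obstruction theory (cf. \cite{lo}).

\begin{lm}\label{ob}
There is a class $o(P)\in\Ext^2_{A_0}(P_0,P_0)$ which vanishes if and only if $P$ has a lifting. In that case the liftings form a torsor under $\Ext^1_{A_0}(P_0,P_0)$, and the automorphism group of each is $\Hom_{A_0}(P_0,P_0)$. These structures are preserved by exact $\wt A$-linear functors commuting with direct sums. If $E$ is an $A$-flat $D$-module on $C\times\Spec A$, then
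$$o(P\boxtimes_AE)=o(P)\otimes1+1\otimes o(E),$$
and differences of liftings obey the same rule.
\end{lm}
\begin{proof}
A lifting is an extension of $P$ by $P_0$ over $\wt A$ on which $\pi^{n+1}$ induces the projection $P\to P_0$. With (\ref{adj}) this gives the statements on $\Ext^1$ and $\Hom$. Choose a surjection $Q\to P$ with $Q$ flat over $\wt A$, and let $Q_1$ be its kernel. Let $o(P)$ be the class of
$$0\to P_0\to Q_1/IQ_1\to Q/IQ\to P\to0.$$
Comparison with direct sums shows that it does not depend on $Q$. It is functorial, and it is zero if $Q$ is a lifting. Conversely, suppose that it is zero. Then the extension $Q_1/IQ_1$ of $Q_1/IQ$ by $P_0$ is the restriction of an extension $\beta$ of $Q/IQ$ by $P_0$ over $A$. The Baer difference of $Q/IQ_1$ and $\beta$ splits over $Q_1/IQ$, and descends to a lifting of $P$.

For the last assertion choose inductively $\wt A$-flat objects $Q^i$, $i\le0$, and maps $\partial:Q^i\to Q^{i+1}$ whose reductions resolve $P$. The map $\partial^2/\pi^{n+1}$ represents $o(P)$. Do the same for $E$, and use $(\partial\otimes1+1\otimes\partial)^2=\partial^2\otimes1+1\otimes\partial^2$. The rule for differences follows from the definition of the Baer sum.
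\end{proof}

\subsection{}\label{hitchin}
Let $\omega$ be the canonical bundle of the curve, $B=\bigoplus_{i=1}^rH^0(C',\omega^i)$, and let $\Sigma\subset T^*C'\times B$ be the universal spectral curve. Its fibers are connected, of arithmetic genus $\gamma=r^2(g-1)+1$. The general fiber is smooth for every $p$. Indeed, being singular at a given point of $T^*C'$ imposes three independent conditions on $b\in B$, except over the Weierstrass points when $r=g=2$, where it imposes two.

Let $M^d\subset T^*(\Bun^d)'$ be the preimage of $B^\circ$, and let $\cG^d$ be its gerbe. We put
$$\cC^d_n=\Mod_n(M^d),\qquad \cC^d_A=\Mod_A(M^d).$$
By \cite{bnr}, $M^d$ is the relative compactified Jacobian of $\Sigma$ in degree $d$. It is smooth, because its points have no automorphisms. It is flat and projective over $B^\circ$, with integral Cohen--Macaulay fibers \cite{aik}. Let $J^d\subset M^d$ be the locus of line bundles, and let $X\subset\Sigma|_{B^\circ}$ be the smooth locus of the fibers. We shall often use the following remark.
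\begin{itemize}
\item[($*$)] In a scheme flat over $B^\circ$, a closed subset which misses the generic fiber and is nowhere dense in every fiber has codimension at least $2$.
\end{itemize}
It applies to the complements of $J^d$ and $X$, and of their fiber products.

\begin{lm}\label{delta}
There are $R_n$-flat objects $\delta_n\in\cC^0_n$, compatible with reduction, such that $\delta_0$ is a splitting of $\cG^0$ on the section $b\mapsto\cO_{\Sigma_b}$ of $J^0$.
\end{lm}
\begin{proof}
The bundle $\cV_0=\bigoplus_{i=0}^{r-1}\omega^{-i}$ has a smooth automorphism group. So it defines a smooth substack of $\Bun^0_n$, closed in some open substack. The $D$-module direct image of $\cO$ under this closed embedding is flat over $R_n$, and its reduction is a splitting on the conormal bundle.

The component $\omega^{-j}\to\omega^{1-i}$ of a Higgs field on $\cV_0$ is zero for $i>j+1$ and a scalar for $i=j+1$. If the spectral curve is integral, these scalars are nonzero. Then $1\in\cO$ generates the spectral sheaf, which is therefore trivial. So the conormal bundle, being reduced, meets $M^0$ exactly in the section. The section is closed in $M^0$, and Lemma \ref{support} applies.
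\end{proof}

\subsection{}\label{hecke}
The Hecke stack classifies inclusions $\cV\subset\cV^+$ with quotient of length one at a point $x\in C$; we again remove the scalars. It has smooth maps $q_1$ to $\Bun^d$ and $q_2$ to $\Bun^{d+1}\times C$. The fibers of $q_2$ are projective spaces of dimension $r-1$. For a $D$-module $N$ on $\Bun^d_n$ put
$$H^i(N)=R^iq_{2*}(q_1^*N\otimes\Omega^\bullet_{q_2}),$$
with its Gauss--Manin connection.

Let $U\subset M^{d+1}\times T^*C'$ be the open set of pairs $(F,y)$ such that the fiber of the sheaf $F$ at $y$ has dimension at most $1$. In case (S) it is the whole space. Let $\Gamma\subset U$ be the closed subscheme where $y$ lies on the spectral curve of $F$. Define $a:\Gamma\to M^d$ by $a(F,y)=\ker(F\to F|_y)$.

\begin{prop}\label{H}
For $i\ne r-1$ the module $H^i(N)$ vanishes on $U$. The functor $H=H^{r-1}$ induces an exact $R_n$-linear functor $\cC^d_n\to\Mod_n(U)$ commuting with direct sums. The map $a$ is flat, and for $N$ killed by $\pi$
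\begin{equation}\label{kernel}
H(N)=a^*N\otimes\cK,
\end{equation}
where $\cK$ is a splitting on $\Gamma$ of the gerbe $(\cG^{d+1}\boxtimes\cG_C)\otimes(a^*\cG^d)^{-1}$.
\end{prop}
\begin{proof}
By the long exact sequence it is enough to treat $N$ killed by $\pi$. We apply \S\ref{gerbes} on smooth charts of $\Bun^{d+1}\times C$; the transfer bimodules are compatible with change of chart.

The module $q_1^*N$ is the pullback of $N$ to the stack $\Theta$ of inclusions $\cV\subset\cV^+$ with a Higgs field $\varphi$ on $\cV$. This stack is smooth of relative dimension $r$ over $T^*(\Bun^d)'$. The map $\iota$ for $q_2$ cuts out in $\Theta$ the zero scheme of a section of a bundle of rank $r-1$. This section is the polar part of $\varphi$ on $\cV^+$. So it vanishes exactly when $\varphi$ preserves $\cV^+$. The map $\pr$ then gives $(\cV^+,\varphi)$ and the eigenvalue $y$ of $\varphi$ on $\cV^+/\cV$; we fix the sign in Serre duality accordingly. Thus the zero scheme classifies spectral sheaves with a quotient of length one (cf. \cite{bb}, \cite{bt}). Over $U$ the map $\pr$ identifies it with $\Gamma$.

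A fiber of $a$ consists of eigenlines of $\varphi$. There is one eigenline for each smooth point $y$ of the spectral curve. At a singular point, $a(F,y)$ is locally the maximal ideal of a plane curve, so the eigenspace has dimension $2$. Hence the fibers of $a$ have dimension at most $1$, and our section is regular on the fibers of $\Theta\to M^d$. Therefore $a$ is flat and $L\iota^*$ has no higher terms over $U$. As the direct image is the de Rham cohomology shifted by $r-1$, the Proposition follows.
\end{proof}

In case (S) we can apply $H$ twice, treating the first copy of $C$ as a parameter. Clearly $H(N\boxtimes_AE)=H(N)\boxtimes_AE$ for $A$-flat $E$.

\begin{lm}\label{comm}
In case (S), over the complement of the diagonal in $C\times C$, the object $H(H(N))$ is equivariant for the transposition, naturally in $N$.
\end{lm}
\begin{proof}
By base change, the Leray spectral sequence and Proposition \ref{H}, $H(H(N))$ is the relative de Rham cohomology in degree $2r-2$ of the pullback of $N$ to the stack of chains $\cV\subset\cV^+\subset\cV^{++}$. Over distinct points such a chain is determined by $\cV\subset\cV^{++}$ and an ordering of the two points. So the transposition acts on this stack.
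\end{proof}

\section{The case of characteristic $p$}\label{charp}

\subsection{}
We use two published results.

First, a connection on $C_0$ lying over $b\in B^\circ$ is a $\cG_C$-twisted sheaf on $\Sigma_b$. The gerbe $\cG_C$ has a splitting $E^0$ on $\Sigma$ \'etale locally over $B^\circ$. The functor $G\mapsto E^0\otimes G$ then identifies the stack of torsion-free sheaves of rank one on spectral curves with the stack of connections \cite[\S3]{g}. The degree of the underlying bundle is $\deg E^0+p\deg G$. Write $\Loc^e_0$ for the stack of connections of degree $e$ over $B^\circ$, and $L^e_0$ for the space obtained by removing the scalars. It is smooth over $k$ and flat over $B^\circ$.

Second, consider a flat projective family of integral curves with planar singularities, of genus $\gamma$, with a section through the smooth locus. Suppose that the curves are smooth or that $p>2\gamma-1$. Let $J\subset\bar J$ be the Jacobian and its compactification. Then the Poincar\'e bundle on $J\times\bar J\cup\bar J\times J$ extends to a sheaf on $\bar J\times\bar J$ (products over the base) which is flat over each factor, with maximal Cohen--Macaulay fibers. It is the kernel of a derived equivalence, whose inverse is given by the dual kernel up to a shift and a twist. The dual sheaf has the same properties. This is due to Mukai \cite{m} and Arinkin \cite{a}; for the bound on $p$ see \cite[Theorem 4.8]{g}.

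\subsection{}
For $F\in J^d$ and $y\in X$ write $\cK(F;y)$ for the fiber of $\cK$ at $(F(y),y)$. All identities between fibers below stand for isomorphisms of twisted sheaves.

\begin{lm}\label{sym}
On $J^d\times_{B^\circ}X\times_{B^\circ}X$ there is an isomorphism
$$s:\cK(F;y_1)\otimes\cK(F(y_1);y_2)\iso\cK(F;y_2)\otimes\cK(F(y_2);y_1)$$
which is the identity for $y_1=y_2$.
\end{lm}
\begin{proof}
Let $\sigma$ exchange $y_1$ and $y_2$. Lemma \ref{comm} and (\ref{kernel}) give such an $s$, with $s\cdot\sigma^*s=1$, where the spectral curve is smooth and $y_1,y_2$ lie over distinct points of $C'$. The prime divisors in the complement are of three kinds: the diagonal; the preimages of divisors in $B^\circ$; and the closure of the locus where $y_1\ne y_2$ lie over the same point. The last locus is irreducible, since passing through such $y_1$ and $y_2$ imposes two independent linear conditions on $b$. So each of these divisors is stable under $\sigma$, and the order of $s$ along it is $0$. Hence $s$ extends to an isomorphism. On the diagonal $s^2=1$, and we change the sign of $s$ if necessary.
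\end{proof}

Let $S$ be smooth over $B^\circ$ and let $E$ be a splitting of $\cG_C$ on $\Sigma_S$. Put $\kappa(F;y)=\cK(F;y)\otimes E_y^{-1}$. For line bundles $F,G$ with $\deg G=0$, let $\langle F,G\rangle$ be the Poincar\'e bundle, so that $\langle F(y),G\rangle=\langle F,G\rangle\otimes G_y$.

\begin{lm}\label{cft}
There is an integer $e$, with $\Loc^e_0$ nonempty, having the following property. If $E$ has degree $e$, there are splittings $Q^d$ of $\cG^d$ on $M^d_S$, for all $d\in\bZ$, and isomorphisms
\begin{equation}\label{rec}
Q^{d+1}(F(y))\simeq Q^d(F)\otimes\kappa(F;y),\qquad F\in J^d_S,\ y\in X_S,
\end{equation}
functorial in $(S,E)$. Replacing $E$ by $E\otimes G$, with $G$ a line bundle of degree $0$, multiplies $Q^d(F)$ by $\langle F,G\rangle^{-1}$.
\end{lm}
\begin{proof}
On the fiber power $X_S^m$ consider the splitting
$$T_m=\delta_0\otimes\kappa(\cO;y_1)\otimes\kappa(\cO(y_1);y_2)\otimes\cdots\otimes\kappa(\cO(y_1+\dots+y_{m-1});y_m)$$
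of the pullback of $\cG^m$. Lemma \ref{sym} lifts the adjacent transpositions to $T_m$. Each Coxeter relation holds up to a unit on $X_S^m$. By ($*$) this unit comes from $S$, and it equals $1$ on the small diagonal. So the symmetric group acts on $T_m$, and each transposition acts trivially over its fixed locus.

Where at most two points coincide, $X_S^m\to\Sym^mX_S$ is \'etale locally a double cover. The fiber square of that cover consists of two copies of it glued along the fixed locus, also when $p=2$. Hence $T_m$ descends to this open part of $\Sym^mX_S$.

For $m\ge2\gamma-1$, the scheme $\Div^m$ of effective Cartier divisors of degree $m$ on $\Sigma_S/S$ is a projective bundle over $J^m_S$. It is smooth, and by ($*$) our open set has complement of codimension at least $2$ in it. So we get a splitting $\bar T_m$ on $\Div^m$. The pullback of $\bar T_{m+1}$ to $\Div^m\times_SX_S$ is $\bar T_m\otimes\kappa$. Therefore the degree $\nu$ of $\bar T_m$ along the fibers of $\Div^m\to J^m_S$ does not depend on $m$.

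Twisting $E$ by a line bundle of degree $j$ lowers $\nu$ by $j$. Thus $\nu+\deg(E)/p$ is independent of $E$ and locally constant on $B^\circ$, hence constant. There is a unique degree $e$ for which $\nu=0$. For this degree $\bar T_m$ descends to $J^m_S$, which defines $Q^m$ and (\ref{rec}) for large $m$.

We continue by descending induction. By (\ref{rec}) one degree higher,
$$Q^{d+1}(F(y_1))\otimes\kappa(F;y_1)^{-1}\simeq Q^{d+2}(F(y_1+y_2))\otimes\kappa(F(y_1);y_2)^{-1}\otimes\kappa(F;y_1)^{-1}.$$
The right side is symmetric by Lemma \ref{sym}. Taking for $y_2$ a local section, we see that the left side is locally a pullback from $J^d_S$. By ($*$) the direct image of $\cO$ under $J^d_S\times_SX_S\to J^d_S$ is $\cO$. So the left side descends canonically to a splitting $Q^d$. By ($*$) again, all $Q^d$ extend to the smooth schemes $M^d_S$. The last assertion is clear for $T_m$, and it is preserved at each step.
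\end{proof}

\begin{prop}\label{modp}
There are $\cG^d$-twisted coherent sheaves $P^d_0$ on $M^d\times_{B^\circ}\Loc^e_0$, of weight $-d$, with the following properties.
\begin{enumerate}
\item $P^d_0$ is flat over $\Loc^e_0$ with maximal Cohen--Macaulay fibers, and is invertible over $J^d$.
\item $P^d_0$ is the kernel of an equivalence $D^b(\QCoh(\Loc^e_0)_d)\iso D^b(\cC^d_0)$, whose inverse is also given by a bounded coherent kernel.
\item $H(P^d_0)\simeq P^{d+1}_0\boxtimes E$ on $U$, where $E$ is the universal connection.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma \ref{cft} to the open substack of $\Loc^e_0$ where $E$ is a splitting. Let $P^d_0$ be the direct image of $Q^d$ under the resulting open embedding. \'Etale locally on $B^\circ$ choose a section of $X$ and a splitting $E^0$ of degree $e$. By the last assertion of the Lemma and ($*$), $P^d_0$ is the tensor product of the splitting $Q^d$ attached to $E^0$ with the dual Poincar\'e sheaf. Properties (1) and (2) are \'etale local on $B^\circ$, so they follow.

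Both sides of (3) are maximal Cohen--Macaulay sheaves on $\Gamma\times_{B^\circ}\Loc^e_0$. For the left side this follows from (\ref{kernel}) and the flatness of $a$. The right side is flat over $\Loc_0^e$ with maximal Cohen--Macaulay fibers. By (\ref{rec}) and ($*$) they are isomorphic outside a subset of codimension at least $2$, hence everywhere.
\end{proof}

\section{Main result}

\subsection{}
Let $L_n$ be obtained from $\Loc_n$ by removing the scalars. A connection with integral spectral curve is stable, so $L_n$ is a quasi-projective scheme \cite{la}. A \emph{flat family} of objects of $\cC^d_n$ on $\Loc_n$ assigns a flat object $P_A\in\cC^d_A$ to every map $\Spec A\to\Loc_n$, compatibly with base change. By descent it is enough to give it when $\Spec A$ is \'etale over $L_n$.

Suppose that $P$ has weight $-d$ and $\cF\in\QCoh(\Loc_n)_d$. Then $\cF\otimes P$ has weight $0$. So it has a value in $\cC^d_n$ on each affine open subset of $L_n$, and this value is exact in $\cF$. The functor with kernel $P$ sends $\cF$ to the \v Cech complex of $\cF\otimes P$ for a finite affine cover of $L_n$.

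\begin{Th}\label{main}
Assume (S) or (I). The stack $\Loc_n$ is smooth over $R_n$. For $n\ge0$ and $d\in\bZ$ there are flat families $P^d_n$ of objects of $\cC^d_n$ on $\Loc_n$, of weight $-d$, with the following properties.
\begin{enumerate}
\item The functor with kernel $P^d_n$ is an equivalence
$$\Phi^d_n:D^b(\QCoh(\Loc_n)_d)\iso D^b(\cC^d_n).$$
It identifies the complexes with coherent cohomology on the two sides.
\item There are isomorphisms $H(P^d_n)\simeq P^{d+1}_n\boxtimes E$ on $U$, where $E$ is the universal connection.
\item The families and the isomorphisms for $n+1$ reduce to those for $n$.
\end{enumerate}
\end{Th}

Here an object of $\cC^d_n$ is coherent if its $\pi$-adic graded pieces are. We first compute some $\Ext$ groups modulo $\pi$, then lift the kernel locally, and then glue. We do not yet know that the integer $e$ of Lemma \ref{cft} is zero; this will come out of the proof.

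\subsection{}
Let $E_0$ be a connection over a $k$-algebra $A_0$ such that $\Spec A_0\to L^e_0$ is \'etale. Write $P^d_0$ also for the pullback of the kernel to $A_0$. Let $T$ be the module of derivations of $A_0$. For $v\in T$, base change along $1+\epsilon v:A_0\to A_0[\epsilon]$ gives a self-extension of any $A_0$-flat object. We denote its class again by $v$. All $\Ext$ groups in the next lemma are taken over $A_0$.

\begin{lm}\label{ext}
\begin{enumerate}
\item $\Ext^*(P^d_0,P^d_0)=\bigwedge^*T$ as algebras. Also $\Hom(E_0,E_0)=A_0$ and $\Ext^1(E_0,E_0)=T$.
\item For $N=P^{d+1}_0\boxtimes E_0$ on $M^{d+1}\times T^*C'$ we have
$$\Ext^*(N,N)={\textstyle\bigwedge^*}T\otimes_{A_0}\Ext^*(E_0,E_0).$$
Restriction to $U$ is bijective in degrees $0$ and $1$, and injective in degree $2$.
\item $H(v)=v\otimes1+1\otimes v$ for $v\in T=\Ext^1(P^d_0,P^d_0)$.
\item In case (S), let $N=P^d_0\boxtimes E_0\boxtimes E_0$. Removing the diagonal of $C\times C$ does not change $\Hom(N,N)=A_0$, and it is injective on $\Ext^1(N,N)=T^{\oplus3}$.
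\end{enumerate}
\end{lm}
\begin{proof}
(1) Extend the scalars to $A_0$ in Proposition \ref{modp}(2). The object $P^d_0$ corresponds to an invertible twisted sheaf on the graph of $\Spec A_0\to L^e_0$. This graph is affine and regularly embedded, with normal bundle $T$. The Koszul complex gives the first claim, and the class of $v$ corresponds to moving the graph along $v$. The other claims hold because $E_0$ is a family of simple connections, \'etale over their moduli space.

(2) The formula is the K\"unneth formula. The sheaf $N$ is maximal Cohen--Macaulay on $M^{d+1}\times_{B^\circ}\Sigma\times_{B^\circ}\Spec A_0$. The part of this scheme outside $U$ is finite over the complement of $J^{d+1}$ in $M^{d+1}\times_{B^\circ}\Spec A_0$. By ($*$) it has codimension at least $3$. So the $\Ext$ groups with support in it vanish in degrees less than $3$.

(3) The functor $H$ commutes with base change, and the isomorphism of Proposition \ref{modp}(3) is $A_0$-linear. So $H(v)$ is the class of $v$ for $P^{d+1}_0\boxtimes E_0$.

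(4) Now $N$ is invertible on its support, and the diagonal cuts out a Cartier divisor $\Delta$ there. The restriction of $\cO(\Delta)$ to $\Delta$ is the pullback of $\omega^{-1}$. The divisor $\Delta$ is finite over $(M^d\times_{B^\circ}\Spec A_0)\times C'$, and the direct image of $\cO_\Delta$ is the pullback of $\cV_0\otimes\cV_0$. This bundle is a sum of nonpositive powers of $\omega$. As $g\ge2$, we get $H^0(\Delta,\cO(j\Delta))=0$ for all $j>0$. Hence $\Hom(N,N(\infty\Delta)/N)=0$, and the long exact sequence gives the claim.
\end{proof}

\subsection{}
Let $A$ be a smooth $R_n$-algebra and let $E$ be a connection over $A$ whose reduction $E_0$ is as above. An \emph{eigensystem} with eigenvalue $E$ consists of flat objects $P^d\in\cC^d_A$, $d\in\bZ$, and isomorphisms $\phi^d:H(P^d)\iso P^{d+1}\boxtimes_AE$ on $U$. We require that their reductions be identified with those of Proposition \ref{modp}.

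The section carrying $\delta_0$ has codimension $\gamma$ in $M^0$. Near it $P^0_0$ is invertible on $M^0\times_{B^\circ}\Spec A_0$, which is flat over $M^0$. So $\RHom(\delta_0,P^0_0)$ is an invertible $A_0$-module placed in degree $\gamma$. Apply (\ref{adj}) to $\delta_n$ and the $\pi$-adic filtration of $P^0$. We find that
$$\ell(P)=\Ext^\gamma_{\cC^0_n}(\delta_n,P^0)$$
is an invertible $A$-module, compatible with reduction and with \'etale base change.

For $n=0$ this defines a line bundle of weight $0$ on $\Loc^e_0$. Tensoring all $P^d_0$ with its inverse, we may assume that it is trivialized. A \emph{normalization} of an eigensystem is a trivialization of $\ell(P)$ lifting this one.

\begin{prop}\label{lift}
Let $\wt A$ be a smooth $R_{n+1}$-algebra lifting $A$, and let $(P^d,\phi^d)$ be a normalized eigensystem over $A$ with eigenvalue $E$.
\begin{enumerate}
\item The connection $E$ lifts to $\wt A$.
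\item For every lifting $\wt E$, the normalized eigensystem lifts to one with eigenvalue $\wt E$. This lifting is unique up to a unique isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{The obstructions.} By Lemma \ref{ob} and Lemma \ref{ext}(2),
\begin{equation}\label{prim}
H(o(P^d))=o(P^{d+1})\otimes1+1\otimes o(E).
\end{equation}
The right side has no component in $T\otimes T$. The functor $H$ respects the Yoneda product. So by Lemma \ref{ext}(3) the component of $H(v\wedge w)$ in $T\otimes T$ is $v\otimes w-w\otimes v$. The resulting map $\bigwedge^2T\to T\otimes T$ is injective in every characteristic. Hence $o(P^d)=0$ for all $d$, and then (\ref{prim}) gives $o(E)=0$. An $\wt A$-flat lifting of $E$ is again a vector bundle, which proves (1).

\emph{The choice of liftings.} Fix $\wt E$ and choose liftings $\wt P^d$. We write the torsor structure of Lemma \ref{ob} additively. Using $\phi^d$, regard $H(\wt P^d)$ as a lifting of $P^{d+1}\boxtimes E$ on $U$. By Lemma \ref{ext}(2) there are unique $\alpha_d,\beta_d\in T$ with
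$$H(\wt P^d)\simeq(\wt P^{d+1}+\alpha_d)\boxtimes(\wt E+\beta_d).$$
Replacing $\wt P^d$ by $\wt P^d+v$ adds $v$ to $\beta_d$, by Lemma \ref{ext}(3). So there is exactly one isomorphism class of liftings $\wt P^d$ for which $\beta_d=0$. We choose it for every $d$.

\emph{The vanishing of $\alpha_d$.} Since $\alpha_d$ is a vector field on $\Spec A_0$, it is enough to show that it vanishes generically. So we may localize $\wt A$, shrink $B^\circ$, and assume (S). Put $\wt N=\wt P^{d+2}+\alpha_{d+1}+\alpha_d$. By Lemma \ref{ext}(3),
$$H(H(\wt P^d))\simeq H(\wt P^{d+1}+\alpha_d)\boxtimes\wt E\simeq\wt N\boxtimes(\wt E+\alpha_d)\boxtimes\wt E.$$
Off the diagonal, Lemma \ref{comm} therefore gives an isomorphism
$$\tau:\wt N\boxtimes(\wt E+\alpha_d)\boxtimes\wt E\iso\wt N\boxtimes\wt E\boxtimes(\wt E+\alpha_d).$$
Its reduction is an automorphism of $P^{d+2}\boxtimes E\boxtimes E$ off the diagonal. By Lemma \ref{ext}(4) and induction along the $\pi$-adic filtration, such an automorphism is a unit of $A$. Dividing $\tau$ by a lifting of this unit, we make it an isomorphism of liftings. So the class $(0,\alpha_d,-\alpha_d)\in T^{\oplus3}$ vanishes off the diagonal. By Lemma \ref{ext}(4), $\alpha_d=0$.

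\emph{Uniqueness.} We have shown that each $\phi^d$ lifts, and that the isomorphism classes of the $\wt P^d$ are forced. The liftings of each $\phi^d$ form a torsor under $A_0$, and so do the liftings of the normalization. The automorphisms of the liftings $\wt P^d$ are sequences $(t_d)\in\prod_dA_0$. Such a sequence changes the lifting of $\phi^d$ by $t_{d+1}-t_d$, and the normalization by $t_0$. This action is simply transitive, which proves (2).
\end{proof}

\subsection{}
We now prove Theorem \ref{main}. Start with $(A_0,E_0)$ as above, and choose compatible smooth liftings $A_n$ of $A_0$. By Proposition \ref{lift} and induction, $E_0$ lifts to a connection over every $A_n$. A line bundle with a connection on $C_n$ has degree $0$ in $R_n$, by the residue theorem. Applying this to the determinant at an $R_n$-point of $\Spec A_n$, we find $e=0$ in every $R_n$. Hence $e=0$.

The maps $\Spec A_n\to L_n$ so obtained have flat source and are \'etale modulo $\pi$. By the fiberwise criterion of flatness they are \'etale, and $L_n$ is smooth over $R_n$ along their images. These images cover $L_n$. So $L_n$ and $\Loc_n$ are smooth.

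By Proposition \ref{lift}(2) and induction on $n$, each pair $(A,E)$ with $\Spec A$ \'etale over $L_n$ carries a normalized eigensystem. Its uniqueness makes it compatible with \'etale base change and with isomorphisms of $E$. So we obtain flat families $P^d_n$ satisfying (2) and (3). The normalization shows that $P^0_n$ has weight $0$. Since $E$ has weight $1$, (2) shows that $P^d_n$ has weight $-d$.

It remains to prove (1). On sheaves killed by $\pi$ the functor $\Phi^d_n$ is $\Phi^d_0$. It takes $R_n$-flat sheaves to complexes of $R_n$-flat objects, so it commutes with $\otimes^L_{R_n}k$. The category $\QCoh(\Loc_n)_d$ has enough flat objects, because $L_n$ is quasi-projective and the fiber of $E$ at an $R$-point of $C$ is a vector bundle of weight $1$. Thus (\ref{adj}) holds on both sides. If $\cF_2$ is killed by $\pi$, the map
\begin{equation}\label{ff}
\RHom(\cF_1,\cF_2)\to\RHom(\Phi^d_n\cF_1,\Phi^d_n\cF_2)
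\end{equation}
is therefore the map induced by $\Phi^d_0$ on $\RHom(\cF_1\otimes^Lk,\cF_2)$. This is an isomorphism by Proposition \ref{modp}(2). The complex $\cF_1\otimes^Lk$ may be unbounded below, but we can truncate it, since $\Phi^d_0$ has bounded amplitude. By the $\pi$-adic filtration, (\ref{ff}) is an isomorphism for all $\cF_2$.

So $\Phi^d_n$ is fully faithful. Its image is triangulated and contains all objects killed by $\pi$, hence it is all of $D^b(\cC^d_n)$. On either side the complexes with coherent cohomology are generated by the coherent objects killed by $\pi$, so they correspond. This completes the proof. \qed

\begin{rem}
Call a bounded complex perfect if its derived reduction modulo $\pi$ is bounded and coherent. On $\Loc_n$ this is the usual notion. The functors $\Phi^d_n$ identify perfect complexes, and by (3) they commute with derived reduction from $R_{n+1}$ to $R_n$. They therefore give an equivalence between the limits over $n$ of the differential graded categories of perfect complexes. This is the correspondence over $R$, with the $\pi$-adic formal stack of connections on the spectral side.
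\end{rem}

\section{Applications}

The first application is a statement about $D$-modules on all of $\Bun^d$, with no localization.

\begin{Th}\label{aut}
Let $p$ be any prime. Let $E$ be a connection of rank $r$ on $C$ whose reduction has a smooth spectral curve $\Sigma_b$. There are nonzero coherent $D$-modules $\mathrm{Aut}^d_n$ on $\Bun^d_n$, flat over $R_n$ and compatible with reduction, such that
$$H^{r-1}(\mathrm{Aut}^d_n)\simeq\mathrm{Aut}^{d+1}_n\boxtimes E_n,\qquad H^i(\mathrm{Aut}^d_n)=0\quad\text{for }i\ne r-1.$$
\end{Th}
\begin{proof}
Take for $B^\circ$ the locus of smooth spectral curves, and pull back $P^d_n$ along the $R_n$-point $E_n$ of $\Loc_n$. The result is supported on the Hitchin fiber over $b$, which is closed in $T^*(\Bun^d)'$. By Lemma \ref{support} it is a $D$-module on $\Bun^d_n$. The proof of Proposition \ref{H} shows that all its Hecke transforms $H^i$ are supported over $b$. So the assertions of Proposition \ref{H} and Theorem \ref{main}(2) hold for it without localization.
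\end{proof}

For the second application we recall \cite[Theorems 1 and 2]{sv}. Let $\Lambda$ be a flat associative $W_{n+1}(k)$-algebra, $n>0$, such that the center $Z_0$ of $\Lambda/p$ is smooth over $k$. Suppose that the bracket $\frac1p[\,,]$ on $Z_0$ comes from a symplectic form $d\eta$. Then the center of $\Lambda$ is isomorphic to $W_{n+1}(Z_0)$. The isomorphism is given by an explicit formula, which involves $\eta$ only for $p=2$.

\begin{Th}\label{witt}
Let $R=W(k)$ and assume (S) or (I). There is an isomorphism of rings
$$W_{n+1}(\cO(B^\circ))\iso\Gamma(\Loc_n,\cO).$$
\end{Th}
\begin{proof}
For $n=0$ this holds because $L_0\to B^\circ$ is proper and flat with integral fibers. For $n>0$ we identify both rings with the center $Z$ of the category $\cC^0_n$.

For an affine open subset of $L_n$ with coordinate ring $A$, the $A$-linear endomorphisms of the value of $P^0_n$ on it are the elements of $A$. This follows from Lemma \ref{ext}(1) and the $\pi$-adic filtration. So $z\in Z$ acts on $P^0_n$ by a function $f$ on $L_n$, and then it acts on $\Phi^0_n(\cF)$ as $\Phi^0_n(f)$. Conversely, by Theorem \ref{main} every function $f$ defines an endomorphism of the identity functor of $\cC^0_n$. The two constructions are mutually inverse, so $Z=\Gamma(\Loc_n,\cO)$.

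Next choose a nonzero object $Q\in\cC^0_n$ as in Lemma \ref{flat}, and let $V\subset M^0$ be an affine open subset. The reduction of $Q$ is a finitely generated projective generator of $\Mod_0(V)$. By (\ref{adj}), $Q$ is one of $\Mod_n(V)$. Hence $\Mod_n(V)$ is the category of right modules over $\Lambda=\End(Q|_V)$. This ring is flat over $R_n$, and $\Lambda/p$ is an Azumaya algebra over $\cO(V)$.

We compute the bracket, working modulo $p^2$ on the chart $Y$. Let $\wt f_1,\wt f_2\in\Lambda$ lift $f_1,f_2\in\cO(V)$. Locally extend the pullback of $f_i$ from $\mu^{-1}(0)$ to $T^*Y'$, and lift the extension to a section $\hat f_i$ of the localized ring $D_Y$. The operators $\wt f_i-\hat f_i$ on the pullback of $Q$ vanish modulo $p$, so their products are zero. Each $\wt f_i$ commutes with each $\hat f_j$. Therefore
$$[\wt f_1,\wt f_2]=-[\hat f_1,\hat f_2].$$
By an observation of Belov-Kanel and Kontsevich \cite[Lemma 4.1]{sv}, the bracket defined by $D_Y$ is, up to sign, the canonical bracket of $T^*Y'$. So the bracket on $\cO(V)$ is, up to sign, that of the symplectic reduction. Its form is the differential of the Liouville form.

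Thus the center of $\Mod_n(V)$ is $W_{n+1}(\cO(V))$, compatibly with restriction to smaller $V$. The categories $\Mod_n(V)$ satisfy Zariski descent, as one checks on $\pi$-adic graded pieces. Hence $Z=W_{n+1}(\cO(M^0))=W_{n+1}(\cO(B^\circ))$.
\end{proof}

\end{document}
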